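\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}

\theoremstyle{definition}
\newtheorem{para}{}[subsection]
\newtheorem{example}[para]{Example}
\theoremstyle{plain}
\newtheorem{thm}[para]{Theorem}
\newtheorem{lemma}[para]{Lemma}
\newtheorem{cor}[para]{Corollary}
\newtheorem{prop}[para]{Proposition}

\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\pr}{pr}
\newcommand{\bG}{\mathbf G}
\newcommand{\bM}{\mathbf M}
\newcommand{\bP}{\mathbf P}
\newcommand{\bS}{\mathbf S}
\newcommand{\bU}{\mathbf U}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fr}{\mathfrak r}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fx}{\mathfrak x}
\newcommand{\fz}{\mathfrak z}
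\newcommand{\cF}{\mathcal F}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\Qp}{\mathbb Q_p}
\newcommand{\Zp}{\mathbb Z_p}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\NN}{\mathbb N}
\newcommand{\vep}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}

\begin{document}

\title[Irreducibility of locally analytic parabolic induction]{A necessary and sufficient condition for the irreducibility of locally analytic parabolic induction}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\small {\bf Abstract.} Let $\bP=\bM\bU$ be a parabolic subgroup of a connected reductive $p$-adic group $\bG$, and let $V$ be an admissible locally analytic representation of $\bM$, of any dimension. We prove that $\Ind_\bP^\bG(V)$ is topologically irreducible if and only if $V$ is topologically irreducible and $U(\fg)\otimes_{U(\fp)}V'$ has no $\fu$-invariant vectors outside $V'$. The method also removes the restrictions on $p$ from the irreducibility theorem for the Orlik--Strauch representations $\cF^\bG_\bP(N,\tau)$, and it gives an irreducibility criterion for the induction of admissible Banach representations.}

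\tableofcontents

\section{Introduction}

Parabolic induction turns an admissible locally analytic representation $V$ of a Levi subgroup $\bM$ into an admissible representation $\Ind_\bP^\bG(V)$ of a $p$-adic reductive group $\bG$. In this paper we determine when the result is topologically irreducible.

The known criteria concern representations $V$ on which the Lie algebra $\fm$ acts locally finitely. For $\dim V<\infty$, Orlik and Strauch \cite{OS1} showed that $\Ind_\bP^\bG(V)$ is topologically irreducible if the generalized Verma module $U(\fg)\otimes_{U(\fp)}V'$ is simple. This extended work of Frommer \cite{Fr} on split groups over $\Qp$. In \cite{OS2}, \cite{OS3} they treated, for split groups, the tensor product of a finite-dimensional and a smooth representation. They attached a representation $\cF^\bG_\bP(N,\tau)$ to a module $N$ in category $\cO$ and a smooth representation $\tau$, and proved an irreducibility theorem for it. That theorem requires $p>2$ in types $B$, $C$, $F_4$ and $p>3$ in type $G_2$. Abe and Herzig \cite{AH} extended it to non-split groups under the same restrictions, and applied it to Banach representations induced from finite-dimensional ones. Ardakov and Schmidt \cite{AS} removed the restrictions on $p$ for certain modules attached to smooth Schubert varieties. We know of no earlier criterion for a general infinite-dimensional $V$, not even for $\bM=\GL_2\times\GL_1$ in $\GL_3$.

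Let $\bG$ be the group of points of a connected reductive group over a finite extension of $\Qp$, and let $\bP=\bM\bU$ be a parabolic subgroup. There is no condition on $p$.

\medskip

{\bf Main result:} {\it Let $V$ be an admissible, or more generally ind-admissible, locally analytic representation of $\bM$. Then $\Ind_\bP^\bG(V)$ is topologically irreducible if and only if $V$ is topologically irreducible and}
$$\big(U(\fg)\otimes_{U(\fp)}V'\big)^{\fu}=V'.$$

If $V'$ is a simple $\fm$-module, the displayed condition says that the generalized Verma module is simple. So the result contains the theorem of \cite{OS1}. We deduce it from a statement which also applies when the condition fails. The representation $\Ind_\bP^\bG(V)$ has a canonical closed subrepresentation $F(V)$, defined by differential equations. If $V$ is irreducible and $\bP$ is \emph{maximal for $V$} in the sense of \ref{jets}, then $F(V)$ is topologically irreducible and lies in every non-zero closed subrepresentation (Theorem \ref{thmB}).

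As in \cite{Fr}, \cite{OS1} and \cite{OS2}, we pass to modules over completed enveloping algebras, and as in \cite{OS2} we compare the summands belonging to different points of $\bG/\bP$. The weight decompositions we use go back to F\'eaux de Lacroix \cite{Fe}. The idea of studying subrepresentations which are stable under locally constant functions on $\bG/\bP$, and the construction of $F(V)$, are due to Emerton \cite{Em}. The new point is that we never prove that a module over a Banach algebra is simple. For general $V$ there is no reason to expect this, and in \cite{OS2} it is the step which restricts $p$. We use instead a noetherian argument at one fixed radius, followed by a compactness argument on $\bG/\bP\times\bG/\bP$ as a second radius varies.

The last section contains three applications. We make the criterion explicit in terms of the infinitesimal character of $V$, we prove the irreducibility of $\cF^\bG_\bP(N,\tau)$ for all $p$, and we treat Banach representations. Two questions are left open. We do not know whether the main result holds for representations of compact type which are not ind-admissible, and we do not determine the composition factors of $\Ind_\bP^\bG(V)$ in general.

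\medskip

{\it Notation.} The base field $L$ is a finite extension of $\Qp$, and the coefficient field $K$ is a complete discretely valued extension of $L$. Enveloping algebras $U(\fg)$, their centers $Z(\fg)$ and distribution algebras $D(G)$ have coefficients in $K$. The antipode of $U(\fg)$ is $a\mapsto\dot a$, and $V'$ is the strong dual of $V$. We put $\vep=1$ for odd $p$ and $\vep=2$ for $p=2$.

\section{Completed enveloping algebras and locally analytic representations}

\subsection{Admissible and induced representations}\label{adm}

We use the theory of \cite{ST1} and \cite{ST2}. A representation of compact type is \emph{ind-admissible} if its restriction to every compact open subgroup is the union of an increasing sequence of closed admissible subrepresentations. Besides the admissible representations, this class contains the compactly induced representations of \cite[\S2]{B}.

For a closed subgroup $P$ of a locally analytic group $G$, let $\Ind_P^G(V)$ be the space of locally analytic $f:G\to V$ with $f(bg)=bf(g)$ for $b\in P$. The group $G$ acts by right translation. If $G$ is compact and $V$ is admissible, then $\Ind_P^G(V)$ is admissible. Indeed, its dual is $D(G)\widehat\otimes_{D(P)}V'$ by \cite[Prop. 5.3]{K2}, and this is the projective limit of the finitely generated $D_r(G)$-modules $D_r(G)\otimes_{D(P)}V'$; cf. \cite[Prop. 2.1.2]{Em}.

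\subsection{Completed enveloping algebras}

In the rest of this section $L=\Qp$. Let $\bG$ be the group of points of a connected reductive group, with Lie algebra $\fg$, and let $G$ be a compact open subgroup.

\begin{para}\label{lattices} {\it Small lattices.}
Call a $\Zp$-lattice $\Lambda\subset\fg$ \emph{small} if $[\Lambda,\Lambda]\subset p\Lambda$ and $\exp$ maps $p^\vep\Lambda$ bijectively onto a uniform open subgroup $H(\Lambda)$ of $\bG$. Every lattice becomes small after multiplication by a high power of $p$, cf. \cite[\S9.4]{DDMS}. For small $\Lambda$, let $A(\Lambda)$ be the completion of $U(\fg)$ in which the ordered monomials in a basis of $\Lambda$ are orthonormal. It is a noetherian Banach algebra. Its finitely generated modules carry a canonical Banach topology, for which submodules are closed and homomorphisms are continuous \cite[Prop. 2.1]{ST2}.

An inclusion $\Lambda_1\subset\Lambda$ induces a continuous homomorphism $A(\Lambda_1)\to A(\Lambda)$. For $\fx\in p^\vep\Lambda$ the series $e^{\fx}=\sum\fx^n/n!$ is a unit of $A(\Lambda)$, and conjugation by it acts on $\fg$ as $\Ad(\exp\fx)$.

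Fix a small $G$-stable lattice $\Lambda_0$ with $H(\Lambda_0)\subset G$. For $n\ge1$ put
$$A_n=A(p^n\Lambda_0),\qquad H_n=H(p^n\Lambda_0).$$
The $H_n$ are normal in $G$.
\end{para}

The next proposition is a form of results of Frommer \cite{Fr} and Kohlhaase \cite[1.4.2]{K1}; see also \cite[\S10]{AW}. A proof is given in the appendix.

\begin{prop}\label{levels}
(i) The map $\exp\fx\mapsto e^\fx$ extends to a flat continuous homomorphism $D(H_n)\to A_n$ which is the identity on $\fg$.

(ii) Let $\cM$ be a coadmissible $D(G)$-module and put $\cM_n=A_n\otimes_{D(H_n)}\cM$. Then $\cM_n$ is finitely generated over $A_n$, the map $\cM\to\cM_n$ is continuous with dense image, and $\cM=\varprojlim\cM_n$.
\end{prop}

The maps in (i) are compatible for varying $n$, because Dirac distributions span a dense subspace. The group $G$ acts on $\cM_n$, semilinearly over $A_n$. If $\cM=\pi'$ and $X$ is a quotient of $\cM_n$, then (ii) identifies $X'$ with a $\fg$-submodule of $\pi$.

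\begin{lemma}[cf. \cite{DS}]\label{center}
A non-zero admissible representation $\pi$ of $G$ contains a non-zero vector killed by an ideal of finite codimension in $Z(\fg)$.
\end{lemma}

\begin{proof}
Choose $n$ with $(\pi')_n\ne0$, and a simple quotient $X$ of this module. By the Quillen lemma of Ardakov and Wadsley \cite[Cor. 8.6]{AW}, every endomorphism of a simple module over an almost commutative affinoid $K$-algebra with commutative Gorenstein slice is algebraic over $K$. This applies to $A_n$, whose slice (the reduction of its unit ball) is a polynomial ring. As $Z(\fg)$ is a finitely generated commutative algebra, it acts on $X$ through a finite-dimensional quotient. The same is then true of $0\neq X'\subset\pi$.
\end{proof}

\subsection{Weight decompositions}

Say that a small lattice $\Lambda$ is \emph{adapted} to $h\in\fg$ if it has a basis of eigenvectors of $\ad h$ with eigenvalues in $\ZZ$.

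\begin{lemma}\label{weights}
Let $\Lambda$ be adapted to $h$. Let $Y$ be an $A(\Lambda)$-module generated by a finite-dimensional $h$-stable subspace $E$ on which the eigenvalues of $h$ lie in $K$. Then there are continuous projections $\pr_c$, $c\in K$, onto the generalized eigenspaces $Y_c$ of $h$, such that $\xi=\sum_c\pr_c\xi$ for all $\xi\in Y$. Each $\pr_c$ lies in the closure of $K[h]$ for pointwise convergence. In particular it preserves every submodule, and it commutes with every continuous operator which commutes with $h$.
\end{lemma}

\begin{proof}
The surjection $A(\Lambda)\otimes_KE\to Y$ intertwines $\tilde h=\ad h\otimes1+1\otimes h$ with $h$. It suffices to prove the assertions for $\tilde h$, since the projections then preserve the kernel, which is closed and $\tilde h$-stable.

Write $\tilde h=s+\nu$, where $s$ is diagonal in an orthonormal basis and $\nu$ is bounded, nilpotent and commutes with $s$. The eigenvalues of $s$ lie in the compact set $\Theta=\mathrm{Spec}(h|_E)+\Zp$. Let $\Theta'\subset\Theta$ be open and closed. By the non-archimedean Stone--Weierstrass theorem there is a polynomial $q$ with $\sup_\Theta|q-1_{\Theta'}|<1$. The operator $q(\tilde h)-q(s)$ is nilpotent, so the binomial formula gives $q(\tilde h)^{p^n}\to1_{\Theta'}(s)$ in norm. As $\Theta'$ shrinks to a point $c$, the operators $1_{\Theta'}(s)$ converge pointwise to the projection onto the $c$-eigenspace of $s$.
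\end{proof}

\section{Parabolically induced representations}

\subsection{The setting and the main theorems}

\begin{para}\label{groups} {\it The groups.}
Let $\bG$ be the group of $L$-points of a connected reductive group over $L$. Bold letters denote groups of $L$-points, and gothic letters their Lie algebras. Fix a maximal split torus and a minimal parabolic subgroup $\bS\subset\bP_0$, with Weyl group $W$ and simple roots $\Delta$. Let $\bP=\bM\bU\supset\bP_0$ be parabolic with $\bM\supset\bS$. Its opposite is $\bP^-=\bM\bU^-$, and $W_\bM$, $\Delta_\bM$ refer to $\bM$. For a root $\alpha$ put $\fg_{(\alpha)}=\fg_\alpha+\fg_{2\alpha}$.

Choose a cocharacter $\mu$ of $\bS$ which is orthogonal to $\Delta_\bM$ and positive on $\Delta\setminus\Delta_\bM$, and put $h=d\mu(1)$. The eigenvalues of $\ad h$ define a $\ZZ$-grading of $U(\fg)$, with $\fm$ in degree $0$ and $\fu$ in positive degrees.

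Let $G$ be the stabilizer of a special point of the apartment of $\bS$ in the extended building. Then $\bG=G\bP_0$. Moreover $G$ is the group of integral points of a smooth model in which $\bS$ extends to a split torus \cite[3.3--3.5]{Ti}. The Lie algebra of this model is a $G$-stable lattice which is the sum of its intersections with the weight spaces of $\bS$. For $L=\Qp$ we take for $\Lambda_0$ in \ref{lattices} a small multiple of it. Then $\Lambda_0$ is adapted to $\Ad(w)h$ for all $w\in W$.
\end{para}

\begin{para} {\it Non-singular modules.}
We call an $\fm$-module $E$ \emph{non-singular} if $(U(\fg)\otimes_{U(\fp)}E)^\fu=E$, where $\fu$ acts trivially on $E$. The induced module is graded, with components $U(\fu^-)_{-i}\otimes E$ for $i\ge0$. An invariant vector of negative degree generates a proper submodule, and every non-zero submodule contains a non-zero invariant vector. Hence a simple module $E$ is non-singular if and only if the induced module is simple.
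\end{para}

\begin{para}\label{jets} {\it Taylor expansions.}
Let $V$ be a locally analytic representation of $\bM$ of compact type, inflated to $\bP$. Let $J_i(V)$ be the space of $\bP$-equivariant functions $q:\bP\bU^-\to V$ whose restriction to $\bU^-$ is a polynomial satisfying $q(\mu(t)^{-1}u\mu(t))=t^iq(u)$. Thus $J_0(V)=V$. Differentiation from the right makes $\bigoplus_iJ_i(V)$ a graded $\fg$-module. Put
$$\ell(V)=\bigoplus\nolimits_i\ell_i(V)=U(\fg)\cdot J_0(V).$$
We say that $\bP$ is \emph{maximal for $V$} if, for $\alpha\in\Delta\setminus\Delta_\bM$, no non-zero element of $J_0(V)$ is killed by a power of $\fg_{(\alpha)}$.

For $f\in\Ind_\bP^\bG(V)$, let $j(f)\in J(V):=\prod_iJ_i(V)$ be the Taylor series of $f|_{\bU^-}$ at $1$. Define
$$F(V)=\Big\{f\in\Ind_\bP^\bG(V)\ \Big|\ j(gf)\in\prod\nolimits_i\overline{\ell_i(V)}\text{ for all }g\in\bG\Big\}.$$
This is a closed subrepresentation.
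\end{para}

\begin{thm}\label{thmA}
Let $V$ be ind-admissible. Then $\Ind_\bP^\bG(V)$ is topologically irreducible if and only if $V$ is topologically irreducible and $V'$ is non-singular. If in addition $V$ is topologically irreducible under $G\cap\bM$, then $\Ind_\bP^\bG(V)$ is topologically irreducible under $G$.
\end{thm}

\begin{thm}\label{thmB}
Let $C$ be $\bG$ or $G$. Suppose that $V$ is ind-admissible and topologically irreducible under $C\cap\bM$, and that $\bP$ is maximal for $V$. Then $F(V)\neq0$, and every non-zero closed $C$-stable subspace of $\Ind_\bP^\bG(V)$ contains $F(V)$. In particular $F(V)$ is topologically irreducible under $C$.
\end{thm}

\subsection{The structure of the proof}

\begin{para} {\it Cutting off functions.}
Put $\cX=\bG/\bP$ and $x_0=\bP\in\cX$. A compact open subset $\Omega\subset\cX$ defines a continuous idempotent on $\Ind_\bP^\bG(V)$ by
$$(e_\Omega f)(g)=1_\Omega(g^{-1}x_0)f(g).$$
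It commutes with $\fg$, and $ge_\Omega=e_{g\Omega}\,g$. For a closed subspace $\sigma$, let $\sigma^\loc$ be the closed subspace of those $f$ with $e_\Omega f\in\sigma$ for all $\Omega$.

Let $B\subset\bU^-$ be compact and open. For a function $q$ in $\bigoplus_iJ_i(V)$ or in $\Ind_\bP^\bG(V)$, let $[q]_B$ be its restriction to $\bP B$, extended by zero. In particular $[v]_B$ is defined for $v\in V$. Put $B_0=G\cap\bU^-$. For a closed $G$-stable subspace $\sigma$ of $\Ind_\bP^\bG(V)$, put
$$V_\sigma=\{v\in V\mid[v]_B\in\sigma\text{ for all compact open }B\subset B_0\}.$$
This is a closed subspace of $V$. By translation under $B_0$, it is enough to test those $B$ which lie in a given neighborhood of $1$.
\end{para}

Both theorems will follow from the next one, in which $V$ need not be irreducible.

\begin{thm}\label{key}
Let $V$ be ind-admissible and let $\bP$ be maximal for $V$. If $\sigma$ is a non-zero closed $G$-stable subspace of $\Ind_\bP^\bG(V)$, then $V_\sigma\ne0$.
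\end{thm}

\begin{para}\label{reductions} {\it Reductions for Theorem \ref{key}.}
(a) Locally $L$-analytic induction is a closed subrepresentation of locally $\Qp$-analytic induction. An admissible representation remains admissible over $\Qp$ \cite[Lemma 3.8]{ST2}. Maximality is a condition on the functions in $J_0(V)$ and does not depend on the base field. After Weil restriction we may therefore assume $L=\Qp$.

(b) Put $P=G\cap\bP$, so that $\Ind_\bP^\bG(V)=\Ind_P^G(V)$ and $\cX=G/P$. Write $V=\bigcup V_i$ with closed admissible $P$-subrepresentations $V_i$. A non-zero $f\in\sigma$ maps $G$ into a Banach space which injects continuously into $V$. By Baire's theorem this space lies in some $V_i$. We replace $V$ by $V_i$, and $\sigma$ by its preimage in $\Ind_P^G(V_i)$. From now on $V$ is only a representation of $P$. This is harmless, since maximality depends only on the $\fm$-module $V$ and passes to submodules.

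(c) By \ref{adm} and Lemma \ref{center} we may shrink $\sigma$ so that it is killed by an ideal $\fz\subset Z(\fg)$ of finite codimension. Let $\gamma:U(\fg)\to U(\fm)$ be the projection along $\fu U(\fg)+U(\fg)\fu^-$. For $z\in Z(\fg)$ we have $(zf)(g)=\gamma(z)f(g)$. So we may replace $V$ by the subspace killed by $\gamma(\fz)$. By Harish-Chandra's theorem $Z(\fm)$ is finite over $\gamma(Z(\fg))$. Hence $h\in Z(\fm)$ now satisfies a polynomial equation on $V$. The hypotheses and the conclusion of Theorem \ref{key} are unaffected by a finite extension of $K$, so we may assume that this polynomial splits.

In \ref{types} and \ref{keyproof} we work in this situation, and we put
$$\pi=\Ind_P^G(V),\qquad\cM=\pi'.$$
\end{para}

\subsection{Modules of highest weight type}\label{types}

\begin{para} {\it Types.}
The solvable algebra $\fr=\Qp h+\fu$ is normalized by $\bP$. For $x=gx_0\in\cX$ put $\fr_x=\Ad(g)\fr$. A vector in a $U(\fg)$-module is \emph{$x$-finite} if it lies in a finite-dimensional $\fr_x$-stable subspace on which $\fr_x$ is triangular over $K$. On such a subspace $\Ad(g)\fu=[\fr_x,\fr_x]$ acts nilpotently. The $x$-finite vectors form a $U(\fg)$-submodule. A finitely generated $A(\Lambda)$-module is \emph{of type $x$} if it is generated by $x$-finite vectors.
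\end{para}

\begin{lemma}\label{typelemma}
Let $g\in\bG$, and let $Y$ be an $A(\Lambda)$-module of type $x=gx_0$.

(i) Quotients of $Y$, and base changes of $Y$ to larger small lattices, are of type $x$. Moreover $Y$ is of type $ax$ for every $a\in H(\Lambda)$.

(ii) If $\Lambda$ is adapted to $\Ad(g)h$, then every submodule of $Y$ is of type $x$.

(iii) Let $w\in W$. Suppose that $\Lambda$ is adapted to $\Ad(g)h$ and to $\Ad(gw)h$, and that $Y\neq0$ is also of type $y=gwx_0$. Then $Y$ is generated by vectors which are both $x$-finite and $y$-finite. Furthermore $Y'$ contains a non-zero element which is killed by $\Ad(g)\fu^-$ and by a power of $\Ad(gw)\fu^-$.
\end{lemma}

\begin{proof}
(i) The first sentence is clear. If $a=\exp\fx$, the unit $e^\fx$ conjugates $\fr_x$ to $\fr_{ax}$, and so carries $x$-finite generators to $ax$-finite generators.

(ii) To simplify the notation, conjugate so that $g=1$. Let $E$ be a finite-dimensional generating subspace on which $\fr$ is triangular, and let $\Sigma$ be the set of eigenvalues of $h$ on $E$. Lemma \ref{weights} applies. Since $U(\fg)E=U(\fp^-)E$ is dense, $Y_c=0$ unless $c\in\Sigma-\NN_0$. So for fixed $c$ we have
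\begin{equation}\label{bounded}
Y_{c+i}=0\quad\text{for all large integers }i.
\end{equation}
Hence every vector of $Y_c$ is killed by a power of $\fu$, and is $x$-finite. A submodule $Y_1$ is stable under all $\pr_c$, so its $x$-finite vectors are dense in it. They generate $Y_1$, because submodules are closed.

(iii) Again let $g=1$. The elements $h$ and $\Ad(w)h$ commute, hence so do their projections $\pr_c$ and $\pr'_{d}$. The images of the maps $\pr_c\pr'_d$ span a dense subspace, and by the proof of (ii) they consist of vectors which are $x$-finite and $y$-finite.

Choose a non-zero continuous functional which factors through some $\pr_c\pr'_d$. By \eqref{bounded} it is killed by a power of $\fu^-$, and likewise by a power of $\Ad(w)\fu^-$. The functionals with these two properties form a $\fg$-submodule of $Y'$, and this submodule contains a non-zero $\fu^-$-invariant element.
\end{proof}

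\begin{lemma}\label{position}
Let $x\ne y$ in $\cX$. There are $g\in G$, $u\in\bU$, $w\in W$ and $\alpha\in\Delta\setminus\Delta_\bM$ such that
$$(x,y)=(gux_0,\,guwx_0)\quad\text{and}\quad\fg_{(\alpha)}\subset\Ad(w)\fu^-.$$
\end{lemma}

\begin{proof}
By the Bruhat decomposition $(x,y)=(g_1x_0,g_1wx_0)$, with $g_1\in\bG$ and $w\ne1$ of minimal length in $W_\bM wW_\bM$. Both $w$ and $w^{-1}$ map the positive roots of $\bM$ to positive roots. In particular $\bM\cap\bP_0$ fixes $x_0$ and $wx_0$. The first claim now follows from $\bG=G\,\bU(\bM\cap\bP_0)$.

Choose $\alpha\in\Delta$ with $w^{-1}\alpha<0$. Then $\alpha\notin\Delta_\bM$. Also $w^{-1}\alpha$ is not a root of $\bM$, since $w$ maps the negative roots of $\bM$ to negative roots. So $w^{-1}\alpha$ is a root of $\fu^-$.
\end{proof}

\begin{para}\label{summands} {\it The summands $\cM_n(x)$.}
The idempotents $e_\Omega$ act on $\cM$ by transposition. If $\Omega$ is $H_n$-stable, then $e_\Omega$ is $D(H_n)$-linear and acts on $\cM_n$. Put $\cM_n(x)=e_{H_nx}\cM_n$. Then $\cM_n$ is the direct sum of these modules over the $H_n$-orbits in $\cX$, and $G$ permutes the summands transitively.

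Evaluation at $1$ embeds $V'$ into $\cM$. Let $x=gx_0$ with $g\in G$. A function in $e_{H_nx}\pi$ which is killed by $H_ngV'$ is zero. So $H_ngV'$ spans a dense subspace of $e_{H_nx}\cM$, and therefore $gV'$ generates $\cM_n(x)$ over $A_n$. The space $gV'$ is killed by $\Ad(g)\fu$, and by \ref{reductions}(c) it consists of $x$-finite vectors. The lattice $p^n\Lambda_0$ is $G$-stable, hence adapted to $\Ad(g)h$. By Lemma \ref{typelemma}, \emph{every subquotient of $\cM_n(x)$ is of type $x$.}
\end{para}

\begin{prop}\label{twopoints}
(i) Let $X\neq0$ be a quotient of $\cM_m(x_0)$ which is of type $wx_0$ for some $w\in W$. Then $X'\subset\pi$ contains a function which is killed by a power of $\Ad(w)\fu^-$ and agrees near $1$ with a non-zero element of $J_0(V)$.

(ii) Suppose that $\bP$ is maximal for $V$. Let $X$ be a simple quotient of $\cM_m(x)$ and let $y\ne x$. Then no non-zero vector of $X$ is both $x$-finite and $y$-finite.
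\end{prop}

\begin{proof}
(i) Lemma \ref{typelemma}(iii) gives $0\ne f\in X'$ which is killed by $\fu^-$ and by a power of $\Ad(w)\fu^-$. The image of $U(\fg)V'=U(\fu^-)V'$ is dense in $X$. So $f$ does not vanish on $V'$, that is, $v=f(1)\ne0$. Since $\fu^-f=0$, the function $f$ is locally constant on $\bU^-$. It therefore agrees with $v\in J_0(V)$ near $1$.

(ii) Suppose that $\xi$ is such a vector, and choose $g,u,w,\alpha$ as in Lemma \ref{position}. Translating by $g^{-1}\in G$, we may assume $x=x_0$ and $y=uwx_0$. Write $u=\exp\fx$ with $\fx\in\fu$. On the $U(\fg)$-module of $x_0$-finite vectors of $X$, the element $\fx$ is locally nilpotent. So $e^{-\fx}$ is a linear automorphism of this module, and it conjugates the action of $\fr_y$ to that of $\fr_{wx_0}$. Hence $e^{-\fx}\xi$ is non-zero and $wx_0$-finite. As $X$ is simple, it is of type $wx_0$. By (i), a non-zero element of $J_0(V)$ is killed by a power of $\Ad(w)\fu^-\supset\fg_{(\alpha)}$. This contradicts maximality.
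\end{proof}

\subsection{Proof of Theorem \ref{key}}\label{keyproof}

Suppose first that $\sigma^\loc\ne0$. Its dual $\mathcal Q$ is a coadmissible quotient of $\cM$ on which the $e_\Omega$ act. Choose $m$ with $\mathcal Q_m\ne0$. By $G$-equivariance $X=e_{H_mx_0}\mathcal Q_m$ is a non-zero quotient of $\cM_m(x_0)$, and $X'\subset\sigma^\loc$. By Proposition \ref{twopoints}(i) with $w=1$, some $f\in\sigma^\loc$ agrees near $1$ with a non-zero $v\in J_0(V)$. For $B$ close to $1$ we get $[v]_B=[f]_B\in\sigma$. Thus $v\in V_\sigma$.

It remains to derive a contradiction from the assumption $\sigma^\loc=0$. Let $\cN\subset\cM$ be the annihilator of $\sigma$.

\medskip

{\it Step 1: a fixed level $m$.} Since $\cM/\cN=\sigma'\ne0$, there is an $m$ with $\cN_m\ne\cM_m$. Then $\cM_m(x_0)\not\subset\cN_m$. Choose a simple quotient $X$ of $\cM_m(x_0)/(\cM_m(x_0)\cap\cN_m)$. Put $\Omega_0=H_mx_0$, and let
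$$\theta:e_{\Omega_0}\cM\longrightarrow X$$
be the resulting $D(H_m)$-linear map. It vanishes on $\cN\cap e_{\Omega_0}\cM$.

Let $\cN^{(k)}=\sum_\Omega e_\Omega\cN$, where $\Omega$ runs over the $H_k$-orbits in $\cX$. These subspaces increase with $k$, and the annihilator of their union is $\sigma^\loc=0$. So their union is dense in $\cM$. The module $\cM_m$ is noetherian and its submodules are closed. Hence $\cN^{(k)}$ generates $\cM_m$ for some $k\ge m$. It follows that $\theta(e_\Omega\cN)\ne0$ for some $H_k$-orbit $\Omega\subset\Omega_0$. We fix $k$ and $\Omega$.

\medskip

{\it Step 2: a varying level $n$.} Put $e=e_\Omega$ and $e'=1-e$, and consider the $D(H_k)$-module
$$\cZ=\cN/\big((\cN\cap e\cM)\oplus(\cN\cap e'\cM)\big).$$
The two projections give isomorphisms
$$e\cN/(\cN\cap e\cM)\ \cong\ \cZ\ \cong\ e'\cN/(\cN\cap e'\cM).$$
By Step 1, $\theta$ induces a non-zero $D(H_k)$-linear map $\cZ\to X$. For every $n\ge k$ it extends to a non-zero $A_n$-linear map
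$$\cZ_n=A_n\otimes_{D(H_n)}\cZ\longrightarrow X.$$

By flatness, $\cZ_n$ is a subquotient of $e\cM_n$, which is a finite direct sum of modules $\cM_n(x)$ with $x\in\Omega$. It is also a subquotient of $e'\cM_n$, which is a finite direct sum of modules $\cM_n(y)$ with $y\notin\Omega$. Filter $\cZ_n$ by the first decomposition and refine the filtration by the second. By \ref{summands}, each graded piece is of some type in $\Omega$ and also of some type in $\cX\setminus\Omega$. Consider the smallest step of the filtration on which the map to $X$ is non-zero. Its graded piece is a finitely generated $A_n$-module $Y_n$ with a non-zero homomorphism $Y_n\to X$, and $Y_n$ is of two types $x_n\in\Omega$ and $y_n\notin\Omega$.

\medskip

{\it Step 3: passage to a limit point.} Let $(x,y)$ be an accumulation point of the sequence $(x_n,y_n)$ in the compact set $\Omega\times(\cX\setminus\Omega)$. Then $x\ne y$. Write $(x,y)=(gx_0,gwx_0)$ with $g\in\bG$ and $w\in W$. Choose $i\geq0$ so large that
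$$\Lambda:=p^i\Ad(g)\Lambda_0\subset p^m\Lambda_0.$$
This lattice is small, and it is adapted to $\Ad(g)h$ and to $\Ad(gw)h$. The $H(\Lambda)$-orbits in $\cX$ are open. So there is an $n\ge k$ with
$$p^n\Lambda_0\subset\Lambda,\qquad x_n\in H(\Lambda)x,\qquad y_n\in H(\Lambda)y.$$
The map $Y_n\to X$ extends to a non-zero $A(\Lambda)$-linear map
$$Y=A(\Lambda)\otimes_{A_n}Y_n\longrightarrow X.$$
By Lemma \ref{typelemma}(i), $Y$ is of type $x$ and of type $y$. By part (iii) of that lemma, $Y$ is generated by vectors which are both $x$-finite and $y$-finite. One of them has non-zero image in $X$. But $x\in\Omega_0$, so $X$ is a simple quotient of $\cM_m(x)=\cM_m(x_0)$. This contradicts Proposition \ref{twopoints}(ii). \qed

\subsection{The subrepresentation $F(V)$ and the Verma module}

We return to an arbitrary base field $L$ and a representation $V$ of $\bM$ of compact type. Sending $f$ to $a\mapsto(af)(1)$ identifies $J(V)$ with $\Hom_{U(\fp)}(U(\fg),V)$, and $J_i(V)$ with $\Hom_K(U(\fu^-)_{-i},V)$. The pairing
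\begin{equation}\label{pairing}
\big(U(\fg)\otimes_{U(\fp)}V'\big)\times J(V)\to K,\qquad\langle a\otimes\phi,\psi\rangle=\phi(\psi(\dot a)),
\end{equation}
is $\fg$-invariant. It identifies the component of degree $-i$ on the left with $J_i(V)'$.

\begin{lemma}\label{FV}
(i) $F(V)$ contains all the functions $[v]_B$.

(ii) If $\sigma$ is closed and $G$-stable and $V_\sigma=V$, then $F(V)\subset\sigma$.

(iii) $F(V)=\Ind_\bP^\bG(V)$ if and only if $V'$ is non-singular.
\end{lemma}

\begin{proof}
(i) The map $j$ is $\bP$-equivariant for the action $(b\psi)(a)=b\cdot\psi(\Ad(b^{-1})a)$ on $J(V)$. The group $\bM$ preserves each $\ell_i(V)$, and $\bU$ acts by the exponential of the action of $\fu$, which raises degrees. So $\prod\overline{\ell_i(V)}$ is $\bP$-stable. Now $j(g[v]_B)$ is zero if $g\notin\bP B$, and it is the translate of $v\in J_0(V)$ by $b$ if $g\in bB$ with $b\in\bP$.

(ii) The space $\sigma$ is closed and $\fg$-stable. So it contains $[q]_B$ for all $q\in\overline{\ell_i(V)}$ and $B\subset B_0$. Let $f\in F(V)$ and $g\in G$, and write $j(gf)=(q_i)_i$. For all $B$ in some neighborhood of $1$, the series $\sum_i[q_i]_B$ converges to $[gf]_B$, which therefore lies in $\sigma$. Thus $e_\Omega f\in\sigma$ for all $\Omega$ in some neighborhood of $g^{-1}x_0$. Since $G$ is transitive on the compact space $\cX$, a finite partition of $\cX$ gives $f\in\sigma$.

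(iii) Testing with the functions $[q]_{B_0}$, we see that $F(V)=\Ind_\bP^\bG(V)$ if and only if each $\ell_i(V)$ is dense in $J_i(V)$. This means that the annihilator of $\ell(V)$ under \eqref{pairing} is zero. That annihilator is the largest graded submodule which is concentrated in negative degrees. It vanishes exactly when there is no $\fu$-invariant vector of negative degree.
\end{proof}

\begin{para}\label{shap} {\it The Shapovalov operators.}
Put $T_i=U(\fu^-)_{-i}$. For an $\fm$-module $E$ consider
$$t_i^E:T_i\otimes E\longrightarrow\Hom_K(U(\fu)_i,E),\qquad\xi\longmapsto(a\mapsto\dot a\,\xi),$$
where $\dot a\xi$ is computed in $U(\fg)\otimes_{U(\fp)}E$. An invariant vector of degree $-i<0$ lies in the kernel. Conversely, if $\xi\neq0$ lies in the kernel, then $U(\fu)\xi$ contains a non-zero invariant vector of negative degree. So $E$ is non-singular if and only if all $t_i^E$ are injective.

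Symmetrization and the Killing form identify the dual of $U(\fu)_i$ with $T_i$, as $\fm$-modules. Then $t_i^E$ is the action on $T_i\otimes E$ of an element
$$t_i\in\big(\End(T_i)\otimes U(\fm)\big)^{\fm}$$
which does not depend on $E$. By Kostant's theorem \cite[Ch. 8]{D}, this algebra is a finitely generated $Z(\fm)$-module. Call $E$ \emph{$Z(\fm)$-finite} if it is killed by an ideal of finite codimension in $Z(\fm)$.
\end{para}

\begin{lemma}\label{invertible}
Let $E$ be $Z(\fm)$-finite, with annihilator $I\subset U(\fm)$. The image $\bar t_i$ of $t_i$ in $\End(T_i)\otimes U(\fm)/I$ is algebraic over $K$, and $E$ is non-singular if and only if all $\bar t_i$ are invertible. If $E=V'$ is non-singular, then $\bP$ is maximal for $V$.
\end{lemma}

\begin{proof}
The first assertion follows from the finiteness just recalled. The algebra $\End(T_i)\otimes U(\fm)/I$ acts faithfully on $T_i\otimes E$. An algebraic operator is injective if and only if its minimal polynomial has non-zero constant term. This proves the second assertion.

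For $E=V'$, the map $t_i^E$ is the transpose of $U(\fu)_i\otimes V\to J_i(V)$, $a\otimes v\mapsto av$. If $E$ is non-singular, then $t_i^E$ is surjective, so this map is injective. Hence no non-zero element of $U(\fu)_i$ kills a non-zero element of $J_0(V)$.
\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem \ref{thmB}]
By Lemma \ref{FV}(i), $F(V)\ne0$. Let $\sigma\ne0$ be closed and $C$-stable. For $b\in C\cap\bM$ we have $b[v]_B=[bv]_{bBb^{-1}}$, so $V_\sigma$ is stable under $C\cap\bM$. It is non-zero by Theorem \ref{key}, hence equal to $V$. Now apply Lemma \ref{FV}(ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
Suppose that $\Ind_\bP^\bG(V)$ is topologically irreducible. Then so is $V$, since a proper non-zero closed subrepresentation of $V$ induces one of $\Ind_\bP^\bG(V)$. Also $F(V)\ne0$ is the whole space, so $V'$ is non-singular by Lemma \ref{FV}(iii).

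Conversely, let $V$ be topologically irreducible and $V'$ non-singular. Apply Lemma \ref{center} to the Weil restriction of $\bM$ and to a non-zero admissible subrepresentation of $V|_{G\cap\bM}$. It gives an ideal of finite codimension in $Z(\fm)$ which kills a non-zero vector of $V$. The vectors killed by this ideal form a closed subrepresentation. So $V$ and $V'$ are $Z(\fm)$-finite. By Lemma \ref{invertible}, $\bP$ is maximal for $V$, and by Lemma \ref{FV}(iii), $F(V)=\Ind_\bP^\bG(V)$. Theorem \ref{thmB} gives the irreducibility under $\bG$, and also the assertion about $G$.
\end{proof}

\section{Examples and applications}

\subsection{The criterion in terms of highest weights}

Non-singularity can be decided in category $\cO$. Work over an algebraic closure $\bar K$. Fix a Cartan subalgebra containing the Lie algebra of $\bS$, and a Borel subalgebra between it and $\fp_0\otimes\bar K$. Let $\delta$ be the half sum of the positive absolute roots. Part (i) below is close to known results on generalized Verma modules induced from simple modules; see \cite{MS} and the references there.

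\begin{prop}\label{explicit}
Let $E\ne0$ be a $Z(\fm)$-finite $\fm$-module with annihilator $I$.

(i) $E$ is non-singular if and only if $U(\fg)\otimes_{U(\fp)}E_1$ is simple for every simple highest weight module $E_1$ of $\fm\otimes\bar K$ which is killed by $I$.

(ii) Suppose that $Z(\fm)$ acts on $E$ by the same character as on a module of highest weight $\lambda$. Then $E$ is non-singular if
\begin{equation}\label{numerical}
\langle\lambda+\delta,\beta^\vee\rangle\notin\ZZ_{>0}\quad\text{for all absolute roots $\beta$ of }\fu.
\end{equation}
If $\lambda+\delta$ is regular, then \eqref{numerical} is also necessary.
\end{prop}

\begin{proof}
(i) If all $\bar t_i$ are invertible, then every module killed by $I$ is non-singular. Suppose that some $\bar t_i$ is not invertible. Then $K[\bar t_i]$ contains an idempotent $e\ne0$ with $e\bar t_i$ nilpotent. A non-zero idempotent does not lie in the Jacobson radical. So $e$ acts non-trivially on $T_i\otimes E_1$ for some simple module $E_1$ over $\bar K$ which is killed by $I$. By Duflo's theorem \cite{Du}, every primitive ideal is the annihilator of a simple highest weight module, so we may take $E_1$ of this kind. Then $t_i^{E_1}$ is not injective.

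(ii) There is at least one module $E_1$ as in (i), and all of them have highest weights in the dot orbit of $\lambda$ under the absolute Weyl group of $\fm$. Both \eqref{numerical} and regularity are constant on this orbit. So it suffices to treat the simple module $E_1$ of highest weight $\lambda$.

Write $\nu\to s_\beta\cdot\nu$ if $\beta>0$ and $\langle\nu+\delta,\beta^\vee\rangle\in\ZZ_{>0}$. By the theorems of Verma and Bernstein--Gelfand--Gelfand \cite[5.1]{Hu}, the simple module $\mathsf L(\nu')$ occurs in the Verma module $\mathsf M(\nu)$ if and only if a chain of arrows leads from $\nu$ to $\nu'$. Under \eqref{numerical}, a chain starting at $\lambda$ uses only roots of $\fm$. Then all composition factors of $\mathsf M(\lambda)$ have highest weights $\nu$ with $\nu(h)=\lambda(h)$. So $U(\fg)\otimes_{U(\fp)}E_1$ has no non-zero submodule in negative degrees, and it is simple.

Now let $\lambda+\delta$ be regular and suppose that \eqref{numerical} fails. The roots $\beta$ with $\langle\lambda+\delta,\beta^\vee\rangle\in\ZZ_{>0}$ form a positive system $\Psi$ in the integral root system of $\lambda$. Some element of $\Psi$ is positive on $h$, hence so is a simple root $\beta_0$ of $\Psi$. Put $\lambda_0=s_{\beta_0}\cdot\lambda$. Then $\lambda\to\lambda_0$ and $\lambda_0(h)<\lambda(h)$.

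Let $n(\nu)$ be the number of arrows starting at $\nu$. It is the length of the element of the integral Weyl group which carries the antidominant weight of the orbit to $\nu$, so it drops along every arrow. As $\beta_0$ is simple in $\Psi$, we have $n(\lambda_0)=n(\lambda)-1$. The kernel of $\mathsf M(\lambda)\to U(\fg)\otimes_{U(\fp)}E_1$ is filtered by quotients of modules $\mathsf M(\nu)$ with $\nu(h)=\lambda(h)$ and $n(\nu)<n(\lambda)$. None of these has $\mathsf L(\lambda_0)$ as a factor. So $\mathsf L(\lambda_0)$ occurs in $U(\fg)\otimes_{U(\fp)}E_1$, which is therefore not simple.
\end{proof}

\begin{example}
Let $\bG=\GL_n(L)$, and let $\bP$ be block upper triangular with $\bM=\GL_k(L)\times\GL_{n-k}(L)$. Let $V$ be any topologically irreducible admissible representation of $\bM$ such that $V'$ has the infinitesimal character of a weight $\lambda$, and write $\lambda+\delta=(a_1,\dots,a_n)$. Then $\Ind_\bP^\bG(V)$ is topologically irreducible if
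$$a_i-a_j\notin\ZZ_{>0}\quad\text{for all }i\le k<j.$$
If the $a_i$ are pairwise distinct, this condition is also necessary.
\end{example}

\subsection{The Orlik--Strauch representations}

Assume that $\fg\otimes_LK$ is split, and make the choices of the previous subsection over $K$. Let $N$ be a simple highest weight module in the parabolic category $\cO^\fp$. Then $E=N^\fu$ is a finite-dimensional, absolutely simple $\fm$-module. Suppose that the action of $\fm$ on $E$ is integrated to a locally analytic action of $\bM$. Let $\mathfrak d$ be the kernel of $U(\fg)\otimes_{U(\fp)}E\to N$, and let $\tau$ be an irreducible smooth representation of $\bM$. In our conventions, the representation defined in \cite{OS2}, \cite{OS3}, \cite{AH} is
$$\cF^\bG_\bP(N,\tau)=\{f\in\Ind_\bP^\bG(E'\otimes\tau)\mid\langle\mathfrak d,j(gf)\rangle=0\text{ for all }g\in\bG\},$$
where the pairing \eqref{pairing} takes values in $\tau$.

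\begin{thm}
Suppose that $N\notin\cO^{\mathfrak q}$ for every parabolic subgroup $\mathbf Q\supsetneq\bP$ defined over $L$. Then $\cF^\bG_\bP(N,\tau)$ is topologically irreducible, for every $p$ and every root system.
\end{thm}

\begin{proof}
Put $V=E'\otimes\tau$. It has countable dimension, and under a compact open subgroup it is a union of finite-dimensional subrepresentations. So it is ind-admissible. As $E$ is absolutely simple over $\fm$, every subrepresentation has the form $E'\otimes\tau_1$, and so $V$ is irreducible. We have $\ell_i(V)=\ell_i(E')\otimes\tau$, which is closed. The annihilator of $\ell(E')$ is the maximal submodule $\mathfrak d$. Hence $\cF^\bG_\bP(N,\tau)=F(V)$. By Theorem \ref{thmB} it suffices to show that $\bP$ is maximal for $V$.

If it is not, there is $\alpha\in\Delta\setminus\Delta_\bM$ such that a power of $\fg_{(\alpha)}$ kills a non-zero element of $E'\subset\ell(E')$. The elements of $\ell(E')$ killed by a power of $\fg_{(\alpha)}$ form a $\fg$-submodule. It contains the simple $\fm$-module $E'$. In particular it contains the lowest weight vector of $E'$, whose weight is $-\lambda$ if $\lambda$ is the highest weight of $N$. This vector is killed by all negative root spaces. By the representation theory of $\mathfrak{sl}_2$, we get $\langle\lambda,\beta^\vee\rangle\in\NN_0$ for every absolute simple root $\beta$ restricting to $\alpha$. So $\lambda$ is dominant integral for the Levi factor of the parabolic subgroup $\mathbf Q$ attached to $\Delta_\bM\cup\{\alpha\}$. Then $N\in\cO^{\mathfrak q}$ by \cite[9.3, 9.4]{Hu}, a contradiction.
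\end{proof}

\subsection{Banach representations}

Let $K$ be finite over $\Qp$ and take $L=\Qp$, which is no restriction by Weil restriction. Let $\Pi$ be an admissible Banach representation of $\bM$, not necessarily unitary. Its space $\Pi^{\rm an}$ of locally analytic vectors is dense and admissible \cite[Thm. 7.1]{ST2}. It need not be irreducible when $\Pi$ is.

\begin{thm}
Suppose that $\Pi$ is topologically irreducible and that $\bP$ is maximal for $\Pi^{\rm an}$. Then the continuous induction $\Ind_\bP^\bG(\Pi)^{\rm cts}$ is topologically irreducible. The maximality holds, for instance, if $(\Pi^{\rm an})'$ has an infinitesimal character satisfying \eqref{numerical}.
\end{thm}

\begin{proof}
The last sentence follows from Proposition \ref{explicit} and Lemma \ref{invertible}. Since $\Pi$ embeds as a closed $P$-subrepresentation in some $C(P,K)^d$, the induced representation embeds in $C(G,K)^d$ and is admissible. Hence a non-zero closed subrepresentation $\Pi_1$ of it contains a non-zero locally analytic vector $f$. The function $(b,g)\mapsto bf(g)=f(bg)$ is locally analytic on $\bM\times\bG$, so $f\in\Ind_\bP^\bG(\Pi^{\rm an})$.

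Apply Theorem \ref{key} to the preimage of $\Pi_1$ in $\Ind_\bP^\bG(\Pi^{\rm an})$. It shows that the space of $v\in\Pi$ with $[v]_B\in\Pi_1$ for all $B\subset B_0$ is non-zero. This space is closed and $\bM$-stable, so it is $\Pi$. Locally constant functions are dense in $C(B_0,\Pi)$. Therefore $\Pi_1$ contains all functions supported on $\bP B_0$, and their translates span the induced representation.
\end{proof}

\section{Appendix: distribution algebras and completed enveloping algebras}

We prove Proposition \ref{levels}. Let $\fx_1,\dots,\fx_d$ be a basis of $\Lambda_0$. Put $H=H(\Lambda_0)$, $g_i=\exp(p^\vep\fx_i)$ and $b_i=g_i-1$. Let $r=p^{-1/p^n}$, and let $D_r(H)$ be the completion of $D(H)$ defined by the canonical $p$-valuation, so that $\|b_i\|=r^\vep$. By \cite[Thm. 4.5 and Thm. 4.10]{ST2}, $\gr D_r(H)$ is the polynomial ring over $\gr K$ in the symbols of the $b_i$, and these completions define the Fr\'echet--Stein structure of $D(H)$.

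Consider
$$c_i=g_i^{p^n}-1=\sum_{j=1}^{p^n}\binom{p^n}{j}b_i^j.$$
If $v_p(j)=n-a$, the $j$-th term has norm at most $p^{-a-\vep p^{-a}}\le p^{-\vep}$, and equality holds for $j=p^n$. So $\|c_i\|=p^{-\vep}$, and the symbol of $c_i$ is a monic polynomial of degree $p^n$ in the symbol of $b_i$. Since $p^{-\vep}<p^{-1/(p-1)}$, the element $p^{n+\vep}\fx_i=\log(1+c_i)$ has the same symbol. Hence $\|p^n\fx_i\|=1$, and the symbols of the elements
$$(p^n\fx_1)^{k_1}\cdots(p^n\fx_d)^{k_d}\,b_1^{l_1}\cdots b_d^{l_d},\qquad k_i\ge0,\quad0\le l_i<p^n,$$
form a basis of $\gr D_r(H)$ over $\gr K$. The norm is discrete and complete, so these elements form an orthogonal basis of $D_r(H)$.

It follows that the closure of $U(\fg)$ in $D_r(H)$ is $A_n$. It also follows that $D_r(H)$ is a free left $A_n$-module on the products $g_1^{l_1}\cdots g_d^{l_d}$ with $0\le l_i<p^n$. These products represent the cosets of $H_n$ in $H$.

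An element $g=\exp\fx$ of $H_n$ is a product of $\Zp$-powers of the $g_i^{p^n}$. So $\|g-1\|\le p^{-\vep}$, and $g=e^{\log g}=e^\fx\in A_n$. By the density of the Dirac distributions, $D(H_n)$ maps continuously into $A_n$. The algebra $D(H)$ is free over $D(H_n)$ on the same coset representatives, so
$$D_r(H)=A_n\otimes_{D(H_n)}D(H).$$
Thus $\cM_n=D_r(H)\otimes_{D(H)}\cM$, and (ii) follows from \cite[\S3]{ST2}. Finally, $D_r(H)$ is flat over $D(H)$ by \cite[Remark 3.2]{ST2}, hence over $D(H_n)$. Since $H_n$ is normal in $H$, the algebra $A_n$ is a direct summand of $D_r(H)$ as a right $D(H_n)$-module. This proves (i). \qed

\end{document}
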